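# Nonuniqueness of weak solutions to the Madelung equations without vacuum or vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that irrotational finite energy weak solutions of the quantum hydrodynamic (Madelung) system on $\mathbb T^d$, $d\ge1$, are not unique, even if the density stays away from zero and the energy is conserved. The densities we construct lie in $C^\alpha$ for every $\alpha<1$. This is optimal: a solution with Lipschitz density comes from the Schrödinger equation, and there is at most one such solution for each datum.

## 1. Introduction

The Madelung equations [Ma], also known as the quantum hydrodynamic system, read

$$\partial_t\rho+\operatorname{div}(\rho u)=0,\tag{1.1a}$$

$$\partial_t(\rho u)+\operatorname{div}\Big(\rho u\otimes u+\frac{\nabla\rho\otimes\nabla\rho}{\rho}\Big)+\nabla p(\rho)=\nabla\Delta\rho,\tag{1.1b}$$

$$\operatorname{curl}u=0.\tag{1.1c}$$

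Here $\rho$ is a density, $u$ is a velocity, and $(t,x)\in[0,T]\times\mathbb T^d$ with $\mathbb T^d=[-\pi,\pi]^d$. We use units in which $\hbar=2$. The pressure $p$ is any smooth function on $(0,\infty)$, and $p\equiv0$ is allowed. The system is a standard model for superfluids, Bose–Einstein condensates and semiconductors.

### 1.1 The Schrödinger equation and the energy

Choose $H$ with $p=\rho H'-H$, and put $h=H'$. If $\psi$ is a smooth, nowhere vanishing solution of

$$i\partial_t\psi+\Delta\psi=\tfrac12h(|\psi|^2)\psi,\tag{1.2}$$

then $\rho=|\psi|^2$ and $\rho u=2\operatorname{Im}(\bar\psi\nabla\psi)$ solve (1.1). Conversely, a smooth solution of (1.1) with $\rho>0$ arises in this way, locally in space. Such solutions conserve the mean $\bar u$ of $u$ (the circulation) and the energy

$$\mathcal E(t)=\int_{\mathbb T^d}\Big(\frac12\rho|u|^2+\frac{|\nabla\rho|^2}{2\rho}+H(\rho)\Big)dx .$$

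Wallstrom [Wa] stressed that the two descriptions are not equivalent unless one also requires $\psi$ to be single valued.

### 1.2 Weak solutions of the Madelung equations are not unique

Every term of (1.1) is a distribution once the energy is finite. Antonelli and Marcati [AM] used (1.2) to construct global weak solutions of finite energy in the whole space, and left their uniqueness open; see also [AMZ].

Two sources of nonuniqueness have been found since. Donatelli, Feireisl and Marcati [DFM] applied convex integration to the solenoidal part of the momentum. This requires several space dimensions and gives up (1.1c). Markowich and Sierra [MS] kept the wave function and exploited the vacuum set $\{\rho=0\}$. In the opposite direction, Wegner [We] proved well-posedness without vacuum in the one-dimensional Gross–Pitaevskii case, for the system in which (1.1b) is replaced by the equation for $u$.

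To our knowledge it has remained open, in every dimension, whether vorticity and vacuum are the only sources of nonuniqueness. We therefore exclude both.

**Definition 1.1 (Weak solution).** A *state* is a pair $\rho\in C([0,T];H^1)$, $u\in C([0,T];L^2)$ such that $\operatorname{curl}u=0$ and $\rho$ lies between two positive constants. A *weak solution* is a state which satisfies (1.1a) and (1.1b) in the sense of distributions.

Write $u=\bar u(t)+\nabla\phi$, where $\phi$ has zero mean. We say that a state is *of class $C^{1-}$* if $\rho,\phi\in C([0,T];C^\alpha)$ for all $\alpha<1$, and we set

$$\|(\rho,u)\|_\alpha=\sup_t\big(\|\rho\|_{C^\alpha}+\|\phi\|_{C^\alpha}+|\bar u|\big).$$

A state is *even* if $\rho$ is even and $u$ is odd in $x$. In that case $\bar u=0$, so the state has a single valued, nowhere vanishing wave function $\sqrt\rho\,e^{i\phi/2}$.

**Theorem 1.2 (Nonuniqueness of weak solutions).** *Let $d\ge1$, and let $(\rho_*,u_*)$ be a smooth solution of (1.1) on $[0,T]$ with $\rho_*>0$ and energy $\mathcal E_*$. Let $e:[0,T]\to[0,\infty)$ be smooth and not identically zero. Then there are infinitely many weak solutions of class $C^{1-}$ such that*

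$$\mathcal E(t)=\mathcal E_*+e(t)\ \text{ for all }t,\qquad (\rho,u)(t)=(\rho_*,u_*)(t)\ \text{ whenever }e(t)=0 .$$

*If $(\rho_*,u_*)$ is even, the solutions may be taken even.*

Smooth irrotational data with positive density launch smooth solutions for a short time, by the local theory for (1.2). Taking $e(0)=0$, we see that uniqueness fails for all such data, including the constant state $(1,0)$. The last assertion shows that Wallstrom's condition does not restore the equivalence of (1.1) and (1.2) at finite energy.

### 1.3 Conservative weak solutions are not unique

The solutions above gain energy, in agreement with the weak-strong uniqueness theorem of [DFM]. For rough data, even exact conservation of energy fails to select a solution.

**Theorem 1.3 (Nonuniqueness of conservative solutions).** *Let $(\rho_*,u_*)$ be as in Theorem 1.2. Every neighborhood of its initial datum in $H^1\times L^2$ contains a datum which has infinitely many weak solutions on $[0,T]$, of class $C^{1-}$ and with constant energy. If $(\rho_*,u_*)$ is even, these solutions may be taken even.*

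Conservative solutions can in fact shadow any smooth irrotational motion that respects mass and total momentum.

**Theorem 1.4 ($h$-principle).** *Let $\rho_*>0$ and $u_*$ be smooth, satisfy (1.1a) and (1.1c), and have $\int\rho_*u_*\,dx$ constant in time. For every $\alpha<1$ and $\varepsilon>0$ there is a weak solution of class $C^{1-}$, with constant energy, such that $\|(\rho-\rho_*,u-u_*)\|_\alpha\le\varepsilon$.*

For example, take $\rho_*=r(x_1-X(t))$ and $u_*=\dot X(1-\bar r/\rho_*)e_1$, where $r>0$ is nonconstant with mean $\bar r$. The mean of $u_*$ is a nonzero multiple of $\dot Xe_1$. Hence conservative weak solutions need not conserve the circulation.

### 1.4 The threshold for uniqueness

As in Onsager's conjecture, flexibility ends at a definite Hölder exponent. Here that exponent is $1$.

**Theorem 1.5 (Rigidity).** *Let $(\rho,u)$ be a weak solution such that $\nabla\rho\in L^\infty_{t,x}$, or such that $\nabla\rho,u\in L^3_{t,x}$. Then $\bar u$ is constant, and $(\rho,u)$ is generated by a solution $\psi$ of (1.2) for which $e^{-i\bar u\cdot x/2}\psi$ is periodic. Two such weak solutions with the same initial datum coincide.*

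We do not determine the threshold in the scale $\nabla\rho,u\in L^r$, where the range $2<r<3$ remains open. We also do not treat the whole space.

## 2. Outline of the proof

### 2.1 The momentum equation and the Bernoulli equation

For smooth $\rho>0$ and $u$, put $s=\log\rho$ and $\zeta=\nabla s+iu$. Define

$$\mathcal M=\partial_t\rho+\operatorname{div}(\rho u),\qquad \mathcal G=\partial_tu+\nabla\big(\tfrac12|u|^2-\tfrac12|\nabla s|^2-\Delta s\big),$$

$$\mathcal F=\partial_t(\rho u)+\operatorname{div}\big(\rho\operatorname{Re}(\zeta\otimes\bar\zeta)\big)+\nabla p(\rho)-\nabla\Delta\rho .$$

Thus (1.1a) and (1.1b) read $\mathcal M=0$ and $\mathcal F=0$. Since

$$\nabla\Delta\rho-\operatorname{div}(\rho\nabla s\otimes\nabla s)=\operatorname{div}(\rho\nabla^2s)=\rho\nabla\big(\Delta s+\tfrac12|\nabla s|^2\big),$$

we have

$$\mathcal F=\rho\,\mathcal G+\nabla p(\rho)+u\,\mathcal M+\rho\,\Xi u,\qquad \Xi_{jk}=\partial_ku_j-\partial_ju_k.\tag{2.1}$$

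If $u=\nabla\phi$ locally and $\psi=e^{(s+i\phi)/2}$, direct differentiation gives

$$2\operatorname{Im}\frac{i\partial_t\psi+\Delta\psi}{\psi}=\frac{\mathcal M}{\rho},\qquad -2\nabla\operatorname{Re}\frac{i\partial_t\psi+\Delta\psi}{\psi}=\mathcal G.\tag{2.2}$$

So (1.2) corresponds to $\mathcal M=0$ together with the Bernoulli equation $\mathcal G+\nabla h(\rho)=0$.

### 2.2 The main result and the main ideas of the proof

We relax (1.1a) and (1.1b) to

$$\mathcal M=0,\qquad \mathcal F=-\operatorname{div}R,\tag{2.3}$$

where the Reynolds stress $R$ is a symmetric matrix.

**Definition 2.1 (Subsolution).** Let $I\subset[0,T]$ be relatively open. A *subsolution on $I$* consists of a state of class $C^{1-}$ and a symmetric $R\in C([0,T];L^1)$ such that:

- (2.3) holds in the sense of distributions;
- on $I\times\mathbb T^d$, the triple $(\rho,u,R)$ is smooth and $R$ is positive definite;
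- $R(t)=0$ for $t\notin I$.

We put $\mathcal R(t)=\int\operatorname{tr}R\,dx$ and call $\mathcal E+\frac12\mathcal R$ the *total energy*. The subsolution is *even* if the state and $R$ are even.

Theorems 1.2–1.4 are consequences of the following result.

**Theorem 2.2 (From subsolutions to solutions).** *Let $(\rho_0,u_0,R_0)$ be a subsolution on $I$, and let $\alpha<1$ and $\varepsilon>0$. There is a weak solution $(\rho,u)$ of class $C^{1-}$ such that:*

1. *$(\rho,u)=(\rho_0,u_0)$ for $t\notin I$;*
2. *its energy equals the total energy of the subsolution at every time;*
3. *$\|(\rho-\rho_0,u-u_0)\|_\alpha\le\varepsilon$.*

*If the subsolution is even, so is the solution.*

The central idea comes from the work of Buckmaster, Shkoller and Vicol [BSV] on the SQG equation. In the scalar form of SQG, the interaction of a wave with its conjugate cancels to leading order, and this had been regarded as an obstruction to convex integration [IV]. They passed to a momentum equation and expanded one order further. The term which survives is the divergence of a rank-one stress.

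The Bernoulli equation has the same obstruction. Its quadratic term is $-\frac12\operatorname{Re}(\zeta\cdot\zeta)$, which has zero average on a wave $\zeta=2iAne^{i\theta}$. The momentum flux $\rho\operatorname{Re}(\zeta\otimes\bar\zeta)$ of the same wave has average $4\rho A^2n\otimes n$. In Section 5.1 we recover the divergence of this tensor from the term of first order in the gradient of the amplitude.

Three further difficulties are absent from [BSV].

First, the linear term $\nabla\Delta\rho$ produces an error as large as the wave itself. We make this error small in $L^1$ by concentrating the wave in thin slabs which travel at the group velocity. Concentration and temporal correctors were introduced for the Navier–Stokes equations in [BV], and fast moving concentrated blocks were used for transport equations in [MoS].

Second, waves cancel only positive stresses, and there is no free pressure with which to restore positivity. We use instead a real potential which travels with the slabs and dominates the large error. Because it moves quickly, it costs only a small change of phase.

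Third, (1.1a) and (1.1c) must hold exactly. We perturb the wave function multiplicatively and remove the remaining mass defect by a weighted Helmholtz projection.

Convex integration has recently been applied to KdV and cubic Schrödinger equations [GMPR, Pe], for singular solutions whose nonlinearity needs a generalized interpretation. For our solutions every nonlinear term is an integrable function.

### 2.3 Notation

Unmarked integrals are over $\mathbb T^d$. The operator $\Delta^{-1}$ annihilates constants. Hölder seminorms are taken over distances at most $1$, so that they increase with $\alpha$. We write

$$\Omega=\{x\in(-\pi,\pi)^d:\ x_1\ne0\},$$

a set of full measure which is invariant under $x\mapsto-x$. Compact support in $I\times\Omega$ refers to the relative topology of $I$.

## 3. Convex integration scheme

### 3.1 Inductive step

**Proposition 3.1 (Main Proposition).** *Let $(\rho,u,R)$ be a subsolution on $I$. Let $K\subset I'\subset I$, with $K$ compact and $I'$ relatively open, and let $\alpha<1$ and $\varepsilon>0$. There is a subsolution $(\tilde\rho,\tilde u,\tilde R)$ on $I$, with the same total energy, which differs from the given one only at times in a compact subset of $I'$ and satisfies*

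$$\|(\tilde\rho-\rho,\tilde u-u)\|_\alpha\le\varepsilon,\tag{3.1}$$

$$\|\tilde\zeta(t)-\zeta(t)\|_{L^2}^2\le\frac{2}{\inf\rho}\,\mathcal R(t)+\varepsilon\quad\text{for all }t,\tag{3.2}$$

$$\tilde{\mathcal R}\le\mathcal R+\varepsilon\ \text{ on }[0,T],\qquad \tilde{\mathcal R}\le\varepsilon\ \text{ on }K.\tag{3.3}$$

*Evenness is preserved.*

### 3.2 Proofs of Theorem 2.2 and Theorems 1.2–1.4

*Proof of Theorem 2.2.* We may assume $\varepsilon<\frac12\inf\rho_0$. Let $\varepsilon_q=4^{-q-1}\varepsilon$ and $\alpha\le\alpha_q\uparrow1$. Given the subsolution of index $q$, the set $K=\{\mathcal R_q\ge\varepsilon_q\}$ is a compact subset of $I$. We apply Proposition 3.1 with this $K$, with $I'=I$, and with $\alpha_q,\varepsilon_q$.

By (3.1), $\rho_q\ge\frac12\inf\rho_0$, and $(\rho_q,u_q)$ converges in every norm $\|\cdot\|_\beta$ with $\beta<1$. By (3.3), $\mathcal R_{q+1}\le2\varepsilon_q$ on $[0,T]$. Since $R_q\ge0$, this gives $R_q\to0$ in $C_tL^1$. By (3.2), $\zeta_q$ converges in $C_tL^2$. We can therefore pass to the limit in (2.3) and in the total energy, and the limit has the stated properties. $\square$

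If $I\ne\emptyset$, Theorem 2.2 yields infinitely many solutions. Indeed, each solution differs from $(\rho_0,u_0)$, because its energy is larger on $I$, and the solutions converge to $(\rho_0,u_0)$ as $\varepsilon\to0$.

*Proof of Theorem 1.2.* Apply Theorem 2.2 to $(\rho_*,u_*)$ with $R=\frac{2e(t)}{d(2\pi)^d}\mathrm{Id}$ and $I=\{e>0\}$. $\square$

*Proof of Theorem 1.4.* The field $\mathcal F(\rho_*,u_*)$ has zero mean. With $\mathcal B$ the inverse divergence of Section 4.1, take $R=-\mathcal B\mathcal F(\rho_*,u_*)+c(t)\mathrm{Id}$. Choose $c(t)$ so that the total energy is constant. If that constant is large, $R$ is positive definite, and Theorem 2.2 applies with $I=[0,T]$. $\square$

*Proof of Theorem 1.3.* As in [DS], we first saturate the energy at $t=0$. Start from the subsolution $(\rho_*,u_*,\delta\,\mathrm{Id})$ on $[0,T]$, with $\delta>0$ small. Its total energy is constant. Let $\tau_q=2^{-q}T$. At step $q\ge0$, apply Proposition 3.1 with

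$$K=[0,\tau_{q+1}],\qquad I'=[0,\tau_q),\qquad \varepsilon_q=4^{-q}\delta,\qquad \alpha_q\uparrow1 .$$

Step $q$ changes nothing outside $[0,\tau_q)$, and on that interval $\mathcal R_q+\mathcal R_{q+1}\le C4^{-q}\delta$. Hence $\zeta_q$ converges in $C_tL^2$, $R_q$ converges in $C_tL^1$, and the states converge in each Hölder norm. The sequence is eventually constant on every interval $[\tau,T]$ with $\tau>0$, and $\mathcal R_q(0)\to0$.

The limit is thus a subsolution on $(0,T]$ with constant total energy. By (3.1) and (3.2), its initial datum lies within $C\sqrt\delta$ of that of $(\rho_*,u_*)$ in $H^1\times L^2$. Theorem 2.2 gives infinitely many conservative solutions with this datum. $\square$

### 3.3 Reduction to a single wave

We use the decomposition of Nash [Na].

**Lemma 3.2 (Geometric lemma).** *For each compact set $\mathcal K$ of positive definite matrices there are unit vectors $n_1,\dots,n_N$ and smooth functions $\gamma_j$ such that $R=\sum_j\gamma_j(R)^2\,n_j\otimes n_j$ for all $R\in\mathcal K$.*

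*Proof.* Let $\xi$ range over the vectors $e_j$ and $e_j+e_k$ with $j<k$. The matrices $\xi\otimes\xi$ form a basis of the symmetric matrices, and their sum $S$ is positive definite. Any $R_0\in\mathcal K$ can be written as $PSP^T$ with $P$ invertible. In the basis $P\xi\otimes P\xi$ all coordinates of $R_0$ equal $1$, so the coordinates remain positive near $R_0$. Cover $\mathcal K$ by finitely many such neighborhoods. Multiply the square roots of the coordinates by subordinate smooth cutoffs whose squares sum to $1$ on $\mathcal K$, and normalize the vectors. $\square$

The next proposition removes one rank-one term. No sign condition on $R$ is needed.

**Proposition 3.3 (A single wave).** *Let $(\rho,u,R)$ be a smooth solution of (2.3) and (1.1c) on $I\times\mathbb T^d$, with $\rho>0$ and $R$ symmetric. Let $n$ be a unit vector. Let $a,\chi_1\in C_c^\infty(I\times\Omega)$ be real, with $0\le\chi_1\le1$ and $\chi_1=1$ on $\operatorname{supp}a$. Let $K_1$ be the projection of $\operatorname{supp}\chi_1$ onto $I$.*

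*For every $\alpha<1$ and $\eta>0$ there is another such triple $(\tilde\rho,\tilde u,\tilde R)$, equal to the first for $t\notin K_1$, such that at all times*

$$\|(\tilde\rho-\rho,\tilde u-u)\|_\alpha\le\eta,\tag{3.4}$$

$$\|\tilde\zeta-\zeta\|_{L^1}\le\eta,\qquad\|\tilde\zeta-\zeta\|_{L^2}^2\le\int\frac{a^2}{\rho}+\eta,\tag{3.5}$$

$$\tilde R=R-a^2n\otimes n+E,\qquad E\ge-\eta\,\mathrm{Id},\qquad\|E\|_{L^1}\le\eta,\tag{3.6}$$

$$\Big|\tilde{\mathcal E}-\mathcal E-\tfrac12\int a^2\Big|\le\eta.\tag{3.7}$$

*If the triple, $a$ and $\chi_1$ are even, so is the new triple.*

Sections 4–6 prove Proposition 3.3. We first deduce the Main Proposition from it.

*Proof of Proposition 3.1.* Choose $\chi\in C_c^\infty(I'\times\Omega)$, even in $x$, with $0\le\chi<1$ and

$$\int(1-\chi^2)\operatorname{tr}R\le\varepsilon/2\quad\text{for }t\in K.$$

Choose an even cutoff $\chi_1\in C_c^\infty(I'\times\Omega)$ with $0\le\chi_1\le1$ and $\chi_1=1$ on $\operatorname{supp}\chi$. On $K_1\times\mathbb T^d$ we have $(1-\chi^2)R\ge\delta\,\mathrm{Id}$ for some $\delta>0$. Lemma 3.2 gives

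$$\chi^2R=\sum_{j=1}^Na_j^2\,n_j\otimes n_j,\qquad a_j=\chi\gamma_j(R).$$

Fix $\eta<\frac12\inf\rho$. Apply Proposition 3.3 successively to $(a_1,n_1),\dots,(a_N,n_N)$, obtaining triples $(\rho_j,u_j,R_j)$. At step $j$ we choose the tolerance $\eta_j\le\eta/N$ so small that $\eta_j\|\zeta_{j-1}-\zeta\|_{L^\infty}\le\eta/N$, where $\zeta_0=\zeta$. Expanding the square and using (3.5),

$$\|\zeta_j-\zeta\|_{L^2}^2\le\|\zeta_{j-1}-\zeta\|_{L^2}^2+\int\frac{a_j^2}{\rho_{j-1}}+\frac{3\eta}{N}.$$

We have $\sum_ja_j^2\le\operatorname{tr}R$ and $\rho_{j-1}\ge\frac12\inf\rho$. So (3.1) and (3.2) hold for $(\tilde\rho,\tilde u)=(\rho_N,u_N)$ when $\eta$ is small.

The last stress is $R_N=(1-\chi^2)R+\sum_jE_j$. By (3.6) and (3.7), the total energy has changed by a smooth function $c(t)$, supported in $K_1$, with $|c|\le C\eta$. Set

$$\tilde R=R_N-\frac{2c(t)}{d(2\pi)^d}\,\mathrm{Id}.$$

This restores the total energy and does not affect (2.3). On $K_1\times\mathbb T^d$ we have $\tilde R\ge(\delta-C\eta)\mathrm{Id}$, and at all times $\tilde{\mathcal R}\le\int(1-\chi^2)\operatorname{tr}R+C\eta$. For small $\eta$ this gives positivity and (3.3). $\square$

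## 4. The perturbation of the wave function

The perturbation depends on a periodic profile $W$ and two large frequencies $\mu$ and $\lambda$, chosen in this order. All estimates are uniform for $t\in K_1$. Constants in $O(\cdot)$ may depend on everything except $\lambda$. We write $o_\mu(1)$ for a quantity which tends to zero as $\mu\to\infty$ with $W$ fixed, uniformly in $t$ and $\lambda$.

### 4.1 Technical preliminaries

#### 4.1.1 Inverse of the divergence and a weighted projector

For a vector field $f$, let $w=\Delta^{-1}f$ and

$$\mathcal Bf=\nabla w+(\nabla w)^T-(\operatorname{div}w)\,\mathrm{Id}.$$

This matrix is symmetric, and $\operatorname{div}\mathcal Bf=f$ if $f$ has zero mean.

For a smooth function $\varrho>0$, let $\mathbb P_\varrho F$ be the unique curl-free $v\in L^2$ such that

$$\int(\varrho v-F)\cdot w=0\quad\text{for all curl-free }w\in L^2.\tag{4.1}$$

Equivalently, $\operatorname{div}(\varrho v)=\operatorname{div}F$ and $\int\varrho v=\int F$. The operator $\mathbb P_\varrho$ exists by the Lax–Milgram lemma, and it is symmetric on $L^2$.

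Writing $v=\bar v+\nabla\varphi$, we have $\operatorname{div}(\varrho\nabla\varphi)=\operatorname{div}(F-\varrho\bar v)$. The Calderón–Zygmund and Schauder estimates for this equation [GM, Chapters 5 and 7] show that $\mathbb P_\varrho$ is bounded on $L^{2d}$ and on $C^{1/2}$. If $\varrho$ and $F$ are smooth in $(t,x)$, so is $v$.

#### 4.1.2 Null families

We call a family $f_\lambda(t,x)$ *null* if it is bounded in $L^\infty_tL^{2d}_x$ and $\sup_t|\int f_\lambda\varphi|\to0$ as $\lambda\to\infty$ for every smooth $\varphi$. By density, the convergence is then uniform for $\varphi$ in compact subsets of the dual space $L^{(2d)'}$.

**Lemma 4.1.** *Let $f_\lambda$ be null.*

1. *$\mathcal Bf_\lambda$ and $\nabla\Delta^{-1}f_\lambda$ tend to zero uniformly.*
2. *If $g_\lambda$ is bounded in $L^\infty_tC^{1/2}_x$, then $g_\lambda f_\lambda$ is null.*
3. *Suppose $\varrho_\lambda\to\rho$ in $L^\infty_tC^{1/2}_x$. For large $\lambda$, the norms of $\mathbb P_{\varrho_\lambda}$ on $L^{2d}$ and $C^{1/2}$ are bounded by a constant depending only on $\rho$. Moreover, $\mathbb P_{\varrho_\lambda}f_\lambda$ is null.*

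*Proof.* The operators in (1) are convolutions with kernels bounded by $C|x|^{1-d}$. These kernels belong to $L^{(2d)'}$, where their translates form a compact set. Part (2) holds because bounded subsets of $C^{1/2}$ are precompact in $C^0$.

For (3), (4.1) gives $\mathbb P_\varrho F=\mathbb P_\rho\big(F-(\varrho-\rho)\mathbb P_\varrho F\big)$. Hence $\mathbb P_{\varrho_\lambda}-\mathbb P_\rho\to0$ in both operator norms. Finally, $\int\mathbb P_\rho f_\lambda\cdot\varphi=\int f_\lambda\cdot\mathbb P_\rho\varphi$, and $\mathbb P_{\rho(t)}\varphi$ is bounded in $C^{1/2}$. $\square$

#### 4.1.3 Phases and profiles

On $\Omega$ define

$$z=\operatorname{sgn}(x_1)\,n\cdot x,\qquad\nu=\nabla z=\pm n,\qquad y=z-2\lambda t,\qquad\theta=\lambda z-\lambda^2t .$$

The factor $\operatorname{sgn}(x_1)$ only serves to make $z$ even. The vector $\nu$ is locally constant, and $\nu\otimes\nu=n\otimes n$.

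A *profile* is a smooth function $F(t,x,y,\theta)$ which is $2\pi/\mu$-periodic in $y$, is $2\pi$-periodic in $\theta$, and does not depend on $(y,\theta)$ outside $\operatorname{supp}\chi_1$. It may also depend smoothly on $1/\lambda$ near $0$. We identify a profile with the smooth function of $(t,x)$ obtained by substituting for $y$ and $\theta$. We write $\langle F\rangle$ for its average in $\theta$, and $\mathcal O_j$ for $\lambda^{-j}$ times a profile.

Let $\nabla_x$ and $\partial_t^0$ denote derivatives at fixed $(y,\theta)$. Then

$$\nabla=\lambda\nu\partial_\theta+D,\qquad D=\nabla_x+\nu\partial_y,\qquad\partial_t=-\lambda^2\partial_\theta-2\lambda\partial_y+\partial_t^0.\tag{4.2}$$

**Lemma 4.2.** *A profile with $\langle F\rangle=0$ is null. If $f\in C_c^\infty(I\times\Omega)$, and $w$ is smooth and $2\pi$-periodic with zero mean, then*

$$\Big|\int f\,w(\mu y)\Big|=o_\mu(1),\qquad\|\mathcal B(f\,w(\mu y))\|_{C^0}=o_\mu(1),$$

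*where $f$ is a vector field in the second estimate.*

*Proof.* Both functions are compactly supported in $\Omega$. Take a periodic primitive, in $\theta$ or of $w$ respectively, and integrate by parts in the direction $\nu$. Against a smooth test function this gains a factor $\lambda^{-1}$ or $\mu^{-1}$ respectively. In the second case the bound is uniform in $t$ and $\lambda$, and the proof of Lemma 4.1(1) applies. $\square$

### 4.2 Construction of the perturbation

For a small complex function $\omega$, set

$$\hat\rho=\rho|1+\omega|^2,\qquad\hat u=u+2\nabla\operatorname{Im}\log(1+\omega).$$

Locally, this replaces $\psi$ by $\psi(1+\omega)$. Since $\zeta=2\nabla\psi/\psi$ and $\mathcal M(\rho,u)=0$, (2.2) gives

$$\mathcal M(\hat\rho,\hat u)=2\hat\rho\operatorname{Im}V,\qquad\mathcal G(\hat\rho,\hat u)=\mathcal G(\rho,u)-2\nabla\operatorname{Re}V,\tag{4.3}$$

where

$$V=\frac{L\omega}{1+\omega},\qquad L=i\partial_t+\Delta+\zeta\cdot\nabla .$$

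We want the potential $V$ to be almost real. By (4.2), $L=\lambda^2L_0+\lambda L_1+L_2$, with

$$L_0=\partial_\theta^2-i\partial_\theta,\qquad L_1=-2i\partial_y+(2\partial_y+2\nu\cdot\nabla_x+\nu\cdot\zeta)\partial_\theta,\qquad L_2=i\partial_t^0+D\cdot D+\zeta\cdot D .$$

Note that $L_0e^{ij\theta}=(j-j^2)e^{ij\theta}$.

Fix a smooth $2\pi$-periodic $W\ge0$ such that $W^2$ has mean $1$. By concentrating $W$, we can make its mean $\bar W$ as small as we like. From now on $W$ stands for $W(\mu y)$. Define

$$A=\frac{a}{2\sqrt\rho}\,W,\qquad G=i(2\nu\cdot\nabla_x+\nu\cdot\zeta)A=g(t,x)\,W,\qquad\kappa=\sup|g| .$$

The function $g$ is supported in $\operatorname{supp}a$ and does not depend on $W,\mu,\lambda$. Let $B(t,x,y)$ be the real profile with zero average in $y$ such that

$$\partial_yB=\kappa\chi_1(W-\bar W).$$

We take

$$\omega=\lambda^{-1}\omega_1+\lambda^{-2}\omega_2+\lambda^{-3}\omega_3,\qquad\omega_1=Ae^{i\theta}+iB,\qquad\omega_2=-\tfrac12\bar Ge^{-i\theta}+C,$$

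where the real profile $C(t,x,y)$ and the profile $\omega_3$ are chosen below.

We have $L_0\omega_1=0$ and $L_0\omega_2=\bar Ge^{-i\theta}$. The derivatives $\partial_yA$ cancel in $L_1\omega_1$, because the slabs move at the group velocity. Thus $L_1\omega_1=Ge^{i\theta}+2\partial_yB$. It follows that $V=V_0+\lambda^{-1}V_1+\mathcal O_2$, where

$$V_0=2\operatorname{Re}(Ge^{i\theta})+2\partial_yB,\qquad V_1=L_2\omega_1+L_1\omega_2+L_0\omega_3-V_0\omega_1.\tag{4.4}$$

In particular $V_0$ is real. Since $L_1C=-2i\partial_yC$,

$$\operatorname{Im}V_1=Y-2\partial_yC+\operatorname{Im}L_0\omega_3,\qquad Y=\operatorname{Im}\big(L_2\omega_1-\tfrac12L_1(\bar Ge^{-i\theta})-V_0\omega_1\big).$$

The profile $Y$ is a real trigonometric polynomial of degree at most two in $\theta$. We may therefore write $Y=Y_0+\operatorname{Im}(Y_1e^{-i\theta}+Y_2e^{-2i\theta})$, with $Y_0$ real and all $Y_j$ independent of $\theta$. Let $b(t,x)$ be the average of $Y_0$ in $y$. Choose $C$, with zero average in $y$, and $\omega_3$ by

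$$2\partial_yC=Y_0-b,\qquad\omega_3=\tfrac12Y_1e^{-i\theta}+\tfrac16Y_2e^{-2i\theta}.$$

Then $\omega$ is supported in $\operatorname{supp}\chi_1$, and

$$\operatorname{Re}V=V_0+\mathcal O_1,\qquad\operatorname{Im}V=\lambda^{-1}b(t,x)+\mathcal O_2.\tag{4.5}$$

It remains to restore the continuity equation and the total momentum. Define

$$\beta(t)=\frac{\int\rho}{\int\hat\rho},\qquad\tilde\rho=\beta\hat\rho,\qquad m=\mathcal M(\tilde\rho,\hat u),\qquad\Pi(t)=\int(\tilde\rho\hat u-\rho u).$$

By (2.3), $\int\rho$ and $\int\rho u$ have zero time derivative. In particular $\int m=0$. Finally set

$$\tilde u=\hat u+v,\qquad v=\mathbb P_{\tilde\rho}F,\qquad F=-\nabla\Delta^{-1}m-(2\pi)^{-d}\Pi.\tag{4.6}$$

Then $\tilde u$ is curl-free, and

$$\mathcal M(\tilde\rho,\tilde u)=0,\qquad\int\tilde\rho\tilde u=\int\rho u.\tag{4.7}$$

For $t\notin K_1$ we have $\omega=0$, $\beta=1$ and $v=0$.

### 4.3 Bounds on the perturbation

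**Lemma 4.3.** *For fixed $W$ and $\mu$, as $\lambda\to\infty$,*

$$\tilde\rho=\rho+O(\lambda^{-1}),\qquad\nabla\tilde\rho=\nabla\rho-2\rho A\nu\sin\theta+O(\lambda^{-1}),\tag{4.8}$$

$$\|m\|_{C^0}+\|v\|_{C^{1/2}}=O(\lambda^{-1}),\tag{4.9}$$

$$\tilde\zeta=\zeta+2iA\nu e^{i\theta}+O(\lambda^{-1}).\tag{4.10}$$

*Moreover, $\partial_tm$ and $v\,\partial_t\tilde\rho$ are null.*

*Proof.* Since $B$ is real, $\hat\rho=\rho+2\lambda^{-1}\rho A\cos\theta+\mathcal O_2$. Hence $\beta=1+O(\lambda^{-1})$, and (4.8) follows from (4.2). By interpolation, $\tilde\rho\to\rho$ in $C^\alpha$ for every $\alpha<1$. By (4.2) and Lemma 4.2, $\lambda^{-1}\partial_t\hat\rho$ is null.

Let $\hat m=\mathcal M(\hat\rho,\hat u)$. By (4.3) and (4.5), $\hat m=2\lambda^{-1}\rho b+\mathcal O_2$. Thus $\partial_t\hat m$ is the sum of the $\theta$-derivative of a profile and a term $\mathcal O_1$, so it is null. Since $\frac d{dt}\int\hat\rho=\int\hat m$, we obtain $\dot\beta=O(\lambda^{-1})$ and $\ddot\beta\to0$. Therefore $m=\beta\hat m+\dot\beta\hat\rho=O(\lambda^{-1})$, and

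$$\partial_tm=\beta\,\partial_t\hat m+\dot\beta\hat m+\ddot\beta\hat\rho+(\lambda\dot\beta)(\lambda^{-1}\partial_t\hat\rho)$$

is null. Likewise $\lambda^{-1}\partial_t\tilde\rho$ is null.

Next, $\hat u=O(1)$, and an integration by parts gives

$$\Pi=\int(\tilde\rho-\rho)\hat u-2\int\nabla\rho\,\operatorname{Im}\log(1+\omega)=O(\lambda^{-1}).$$

Hence $\|F\|_{C^{1/2}}=O(\lambda^{-1})$, and Lemma 4.1(3) gives (4.9). The family $v\,\partial_t\tilde\rho=(\lambda v)(\lambda^{-1}\partial_t\tilde\rho)$ is null by Lemma 4.1(2). Finally, $\tilde\zeta=\zeta+2\nabla\log(1+\omega)+iv$, which gives (4.10). $\square$

The functions $\tilde\rho-\rho$ and $\log(1+\omega)$ are $O(\lambda^{-1})$ and have bounded gradients. Together with (4.9), this yields

$$\|(\tilde\rho-\rho,\tilde u-u)\|_\alpha=O(\lambda^{\alpha-1}).\tag{4.11}$$

By (4.10) and Lemma 4.2, applied to $W-\bar W$ and to $W^2-1$,

$$\|\tilde\zeta-\zeta\|_{L^1}\le C_0\bar W+o_\mu(1)+O(\lambda^{-1}),\qquad\|\tilde\zeta-\zeta\|_{L^2}^2=\int\frac{a^2}\rho+o_\mu(1)+O(\lambda^{-1}).\tag{4.12}$$

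Here and below, $C_0$ denotes constants independent of $W,\mu,\lambda$.

## 5. The Reynolds stress error

### 5.1 Oscillation error

**Lemma 5.1 (Oscillation error).** *Let $\hat{\mathcal F}=\mathcal F(\tilde\rho,\hat u)$. Then*

$$\hat{\mathcal F}=-\operatorname{div}\big(R-a^2n\otimes n+2\rho V_0\,\mathrm{Id}+S_1\big)+Z+f_1,$$

*where $S_1=O(\lambda^{-1})$ is symmetric, $f_1$ is null, and*

$$Z=(W^2-1)\operatorname{div}(a^2n\otimes n)+4\kappa\chi_1(W-\bar W)\nabla\rho .$$

*Proof.* Multiplying the density by $\beta(t)$ does not change $\mathcal G$. By (2.1) and (4.3),

$$\hat{\mathcal F}-\mathcal F(\rho,u)=-2\tilde\rho\,\nabla\operatorname{Re}V+\nabla\big(p(\tilde\rho)-p(\rho)\big)+(\tilde\rho-\rho)\mathcal G(\rho,u)+m\hat u .$$

The last two terms are $O(\lambda^{-1})$, and we put them in $f_1$. We write the first as

$$-2\nabla(\tilde\rho\operatorname{Re}V)+2\operatorname{Re}V\,\nabla\tilde\rho ,$$

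and we set

$$S_1=\big(2\tilde\rho\operatorname{Re}V-2\rho V_0-p(\tilde\rho)+p(\rho)\big)\mathrm{Id}=O(\lambda^{-1}).$$

The remaining term is the high-high-low interaction. By (4.5) and (4.8),

$$2\operatorname{Re}V\,\nabla\tilde\rho=2V_0\big(\nabla\rho-2\rho A\nu\sin\theta\big)+O(\lambda^{-1}).$$

By Lemma 4.2, this equals the $\theta$-average of the leading profile up to a null family. From (4.4) we read off $\langle V_0\rangle=2\partial_yB$ and $\langle V_0\sin\theta\rangle=-\operatorname{Im}G$. Moreover,

$$\rho A\operatorname{Im}G=2\rho A\,\nu\cdot\nabla_xA+A^2\,\nu\cdot\nabla\rho=\nu\cdot\nabla_x(\rho A^2).$$

Since $4\rho A^2=a^2W^2$, the average is

$$4\partial_yB\,\nabla\rho+4\nu\,(\nu\cdot\nabla_x)(\rho A^2)=4\partial_yB\,\nabla\rho+W^2\operatorname{div}(a^2n\otimes n)=\operatorname{div}(a^2n\otimes n)+Z .$$

As $\mathcal F(\rho,u)=-\operatorname{div}R$, the lemma follows. $\square$

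By Lemma 4.2,

$$\|\mathcal BZ\|_{C^0}+\Big|\int Z\Big|=o_\mu(1).\tag{5.1}$$

### 5.2 Corrector error

Adding $v$ to the velocity gives

$$\mathcal F(\tilde\rho,\tilde u)=\hat{\mathcal F}+\partial_t(\tilde\rho v)-\operatorname{div}S_2,\qquad S_2=-\tilde\rho(\hat u\otimes v+v\otimes\hat u+v\otimes v)=O(\lambda^{-1}).$$

**Lemma 5.2 (Corrector error).** *We have $\partial_t(\tilde\rho v)=f_2+Z'$, where $f_2$ is null and $\|Z'\|_{C^0}\le C_0|\int Z|$ for large $\lambda$.*

*Proof.* Differentiating (4.1) in time gives $\partial_tv=\mathbb P_{\tilde\rho}(\partial_tF-v\,\partial_t\tilde\rho)$. By Lemma 5.1, $\dot\Pi=\int\hat{\mathcal F}=\int Z+\int f_1$. Hence

$$\partial_tF=-(2\pi)^{-d}\int Z-(2\pi)^{-d}\int f_1-\nabla\Delta^{-1}\partial_tm .$$

The last two terms tend to zero uniformly, by Lemmas 4.1(1) and 4.3. Set $Z'=-(2\pi)^{-d}\tilde\rho\,\mathbb P_{\tilde\rho}(\int Z)$. Then

$$f_2=v\,\partial_t\tilde\rho+\tilde\rho\,\mathbb P_{\tilde\rho}\Big(\partial_tF+(2\pi)^{-d}\int Z-v\,\partial_t\tilde\rho\Big).$$

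This family is null by Lemma 4.3 and Lemma 4.1(2),(3). The bound on $Z'$ also follows from Lemma 4.1(3). $\square$

### 5.3 Concluding bounds on the new Reynolds stress

Put $f=Z+Z'+f_1+f_2$. By (4.7), $\mathcal F(\tilde\rho,\tilde u)$ has zero mean, and therefore so does $f$. Consequently $(\tilde\rho,\tilde u,\tilde R)$ solves (2.3) with

$$\tilde R=R-a^2n\otimes n+E,\qquad E=2\rho V_0\,\mathrm{Id}+E',\qquad E'=S_1+S_2-\mathcal Bf .$$

The matrix $E$ is smooth and symmetric, and it vanishes for $t\notin K_1$. By (5.1), Lemma 5.2 and Lemma 4.1(1),

$$\limsup_{\lambda\to\infty}\ \sup_t\|E'\|_{C^0}=o_\mu(1).\tag{5.2}$$

The term $2\rho V_0$ is not uniformly small, but the choice of $B$ gives it almost a sign. Indeed,

$$V_0=2W\big(\operatorname{Re}(ge^{i\theta})+\kappa\chi_1\big)-2\kappa\chi_1\bar W,$$

and $|g|\le\kappa\chi_1$. Thus $V_0\ge-2\kappa\bar W$ and $|V_0|\le\kappa\chi_1(4W+2\bar W)$. By Lemma 4.2,

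$$2\rho V_0\ge-C_0\bar W,\qquad\|2\rho V_0\|_{L^1}\le C_0\bar W+o_\mu(1).\tag{5.3}$$

## 6. The energy increment

We have $\mathcal E=\int\big(\frac12\rho|\zeta|^2+H(\rho)\big)$. By (4.8) and (4.10), the new energy density equals the old one plus

$$2\rho A^2+2\rho A\operatorname{Re}\big(ie^{i\theta}\,\nu\cdot\bar\zeta\big)+O(\lambda^{-1}).$$

The first term is $\frac12a^2W^2$, and the second has zero average in $\theta$. Lemma 4.2 gives

$$\limsup_{\lambda\to\infty}\ \sup_t\Big|\tilde{\mathcal E}-\mathcal E-\tfrac12\int a^2\Big|=o_\mu(1).\tag{6.1}$$

*Proof of Proposition 3.3.* First choose $W$ so that $C_0\bar W$ is small compared with $\eta$. Next choose $\mu$ so that all the quantities $o_\mu(1)$ are small compared with $\eta$. Finally take $\lambda$ large. Then (4.11) gives (3.4), and (4.12) gives (3.5). The bounds (5.2) and (5.3) give (3.6), and (6.1) gives (3.7).

Suppose the triple, $a$ and $\chi_1$ are even. Then $z$ is even, while $\nu$ and $\zeta$ are odd, so $L_0,L_1,L_2$ preserve even profiles. Hence $\omega$, $\tilde\rho$ and $m$ are even, $\hat u$ is odd, and $\Pi=0$. By uniqueness in (4.1), $v$ is odd. It follows that $S_1$ and $S_2$ are even, $f$ is odd, and $\tilde R$ is even. $\square$

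This completes the proofs of Theorem 2.2 and Theorems 1.2–1.4.

## A. Appendix: proof of Theorem 1.5

We use a commutator argument of the kind introduced in [CET]; for its application to energy conservation in Korteweg fluids, see [DGST]. Both hypotheses take the form $\nabla\rho\in L^r_{t,x}$ and $\nabla\rho,u\in L^{2r'}_{t,x}$, with $r=\infty$ or $r=3$.

**The Bernoulli equation.** Let a subscript $\epsilon$ denote mollification in $x$, and put $u^\epsilon=(\rho u)_\epsilon/\rho_\epsilon$. Then $u^\epsilon\to u$ and $\nabla\rho_\epsilon\to\nabla\rho$ in $L^{2r'}$, while $\rho_\epsilon\to\rho$ boundedly and almost everywhere. The pair $(\rho_\epsilon,u^\epsilon)$ solves (2.3) with

$$R_\epsilon=Q(\rho,u)_\epsilon-Q(\rho_\epsilon,u^\epsilon),\qquad Q(\rho,u)=\rho\operatorname{Re}(\zeta\otimes\bar\zeta)+p(\rho)\,\mathrm{Id},$$

and $R_\epsilon\to0$ in $L^{r'}$. Dividing (2.1) by $\rho_\epsilon$,

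$$\mathcal G(\rho_\epsilon,u^\epsilon)+\nabla h(\rho_\epsilon)=-\operatorname{div}\frac{R_\epsilon}{\rho_\epsilon}-\frac{R_\epsilon\nabla\rho_\epsilon}{\rho_\epsilon^2}-\Xi^\epsilon u^\epsilon .$$

The first two terms on the right tend to zero in distributions, because $\nabla\rho_\epsilon$ is bounded in $L^r$.

Since $u$ is curl-free and $\rho\in H^1$, we have $\partial_k(\rho u_j)-\partial_j(\rho u_k)=u_j\partial_k\rho-u_k\partial_j\rho$. Therefore

$$\rho_\epsilon\Xi^\epsilon_{jk}=(u_j\partial_k\rho-u_k\partial_j\rho)_\epsilon-(u^\epsilon_j\partial_k\rho_\epsilon-u^\epsilon_k\partial_j\rho_\epsilon).$$

This tends to zero in $L^{(2r')'}$. For $r=\infty$ we use here that $\nabla\rho_\epsilon$ converges boundedly and almost everywhere. Thus $\Xi^\epsilon u^\epsilon\to0$ in $L^1$.

Passing to the limit, also in $\mathcal M(\rho_\epsilon,u^\epsilon)/\rho_\epsilon=0$, we obtain in distributions

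$$\partial_tu+\nabla\big(\tfrac12|u|^2-\tfrac12|\nabla s|^2-\Delta s+h(\rho)\big)=0,\qquad\partial_ts+\operatorname{div}u+u\cdot\nabla s=0 .$$

**The wave function.** The first equation shows that $\bar u$ is constant. After adding a function of time to $\phi$, the function $\ell=\frac12(s+i\phi+i\bar u\cdot x)$ satisfies

$$i\partial_t\ell+\Delta\ell+\nabla\ell\cdot\nabla\ell=\tfrac12h(\rho).$$

Mollifying and exponentiating,

$$(i\partial_t+\Delta)e^{\ell_\epsilon}=e^{\ell_\epsilon}\Big(\tfrac12h(\rho)_\epsilon+\nabla\ell_\epsilon\cdot\nabla\ell_\epsilon-(\nabla\ell\cdot\nabla\ell)_\epsilon\Big).$$

The factor $e^{\ell_\epsilon}$ is bounded, and the commutator tends to zero in $L^1$. Hence $\psi=e^\ell$ solves (1.2).

**Uniqueness.** Two solutions with the same datum have the same $\bar u$, and we may normalize their wave functions to agree at $t=0$. The periodic functions $\Psi=e^{-i\bar u\cdot x/2}\psi$ lie in $C_tL^2$ and solve

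$$i\partial_t\Psi+(\nabla+i\bar u/2)^2\Psi=\tfrac12h(|\Psi|^2)\Psi .$$

Both take values in a compact annulus, on which the nonlinearity is Lipschitz. The linear flow is unitary on $L^2$. Duhamel's formula and Grönwall's inequality show that the two functions coincide. $\square$
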